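# Splitting loops in networks: a proof of the fair representation conjecture for two matroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aharoni, Berger, Kotlar and Ziv conjectured that, for any two matroids and any partition of their ground set, some common independent set contains its proportional share of every part, rounded down, up to one element. We prove this conjecture. It contains the conjecture of Aharoni, Alon, Berger, Chudnovsky, Kotlar, Loebl and Ziv on almost fair representation by matchings in $K_{n,n}$. The main step is a sharp rounding theorem: a fractional common independent set of size at least an integer $r$ can be rounded to a common independent set of size at least $r-m+1$ without increasing any of $m$ given nonnegative weights. A weaker bound for matchings in general graphs applies the loop splitting of Aslam, Chen, Frick, Saloff-Coste, Setiabrata and Thomas to alternating cycles.

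## 1. Introduction

All ground sets are finite. We identify a set with its indicator vector and write $x(S)=\sum_{e\in S}x_e$. The independence polytope of a matroid $M$ on $E$ is
$$P(M)=\{x\in\mathbb R^E_{\ge0}: x(S)\le \operatorname{rk}_M(S)\text{ for all }S\subseteq E\}.$$

### The problem

For a loopless matroid $M$, let $\zeta(M)=\max_{S\ne\emptyset}|S|/\operatorname{rk}_M(S)$. For every partition $E_1,\dots,E_m$ of $E$, some independent set contains at least $\lfloor |E_i|/\zeta(M)\rfloor$ elements of each $E_i$. The following conjecture says that a second matroid costs only one element per part.

**Conjecture** (Aharoni, Berger, Kotlar and Ziv [2]). *Let $M_1,M_2$ be loopless matroids on $E$, and let $\zeta=\max(\zeta(M_1),\zeta(M_2))$. For every partition $E_1,\dots,E_m$ of $E$ there is a common independent set $I$ with*
$$|I\cap E_i|\ge\lfloor |E_i|/\zeta\rfloor-1\qquad\text{for all }i.$$

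For matchings in a bipartite graph, $\zeta$ is the maximum degree $\Delta$. The case of $K_{n,n}$ was conjectured earlier by Aharoni, Alon, Berger, Chudnovsky, Kotlar, Loebl and Ziv [1].

The term $-1$ is necessary, as a 4-cycle partitioned into its two perfect matchings shows. A stronger form proposed in [1], in which only one part falls short, implies Stein's equi-$n$-square conjecture and is therefore false by [12].

### Previous results

To my knowledge, the best previous results are the following.

- For general matroids and **two parts**, the weaker bound $\lfloor(1/\zeta-1/|E|)|E_i|\rfloor-1$ holds [2].
- The conjecture holds for $K_{n,n}$ with **at most three parts**. It also holds for matchings in a path or a cycle with any number of parts [1].
- For matchings and any number of parts, topological Hall theorems give $\lfloor |E_i|/(2\Delta)\rfloor$, about half of the conjectured share (see [1, §1.2]).
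- The equitability theorem of [3] treats two parts for a matroid and its dual, when the ground set is a disjoint union of two bases.

Related work bounds the total error over all parts. Hogan, Scott and Tsarev [9] recently proved that every $k$-edge-coloured $K_{n,n}$ or $K_{2n}$ has a perfect matching whose colour counts are within $O(k^2)$ of proportional in $\ell_1$. This resolved a conjecture of Pardey and Rautenbach [11].

### New results

**Theorem 1.** *Let $M_1,M_2$ be matroids on $E$, let $x\in P(M_1)\cap P(M_2)$, and let $E_1,\dots,E_m$ partition $E$. There is a common independent set $I$ with*
$$|I\cap E_i|\ge\lfloor x(E_i)\rfloor-1\qquad\text{for all }i.$$

The constant vector $1/\zeta$ lies in both polytopes, so **Theorem 1 proves the conjecture in full**. In particular, every partition of $E(K_{n,n})$ admits a perfect matching with at least $\lfloor|E_i|/n\rfloor-1$ edges in each part, since any matching in $K_{n,n}$ extends to a perfect one.

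We deduce Theorem 1 from a rounding theorem.

**Theorem 2.** *Let $x\in P(M_1)\cap P(M_2)$ and $w_1,\dots,w_m\in\mathbb R^E_{\ge0}$, where $m\ge1$. There is a common independent set $I$ with*
$$|I|\ge\lfloor x(E)\rfloor-(m-1)\qquad\text{and}\qquad w_i(I)\le w_i\cdot x\quad\text{for all }i.$$
*The loss $m-1$ is optimal for every $m$, already for matchings in simple regular bipartite graphs.*

For graphs that need not be bipartite we also obtain a linear loss.

**Theorem 3.** *Let $x$ be a convex combination of matchings of a graph with edge set $E$, and let $w_1,\dots,w_m\in\mathbb R^E_{\ge0}$. There is a matching $Z$ with $|Z|\ge x(E)-2m$ and $w_i(Z)\le w_i\cdot x$ for all $i$.*

These theorems improve the quadratic bounds of [9] for perfect matchings in $K_{n,n}$ and $K_{2n}$ to linear ones, in the general vector setting of that paper.

**Corollary 4.** *Let $G$ be $K_{n,n}$ or $K_{2n}$, with edge set $E$. Let $\psi:E\to\mathbb R^k$ satisfy $\|\psi(e)\|_1\le1$ for all $e$. Then $G$ has a perfect matching $Z$ with*
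$$\Big\|\psi(Z)-\frac n{|E|}\psi(E)\Big\|_1\le\begin{cases}4k&\text{if }G=K_{n,n},\\ 8k+4&\text{if }G=K_{2n}.\end{cases}$$

### Method and credit

Theorem 3 uses an idea of Aslam et al. [4]. Necklace splitting applies to the increments of arbitrary continuous functions, and hence to the coordinates of a loop. A loop can therefore be cut and reassembled in a balanced way, with a number of cuts that depends on the dimension and not on the loop.

Our loops are alternating cycles, and their coordinates are cumulative signed weights. Section 2 applies the splitting theorem of [4] directly and proves Theorem 3.

Theorem 2 requires splitting a whole network of interlocking loops in arbitrary proportions, so the symmetry used in [4] is unavailable. Instead, we open each loop at its lowest point for a weighted sum of the coordinates. General position bounds the total number of openings by $m-1$. The ways of reassembling the opened network form a contractible space, and Brouwer's theorem finds a weighted sum for which all $m$ bounds hold together.

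Several other ideas are borrowed.

- Necklace arguments were applied to matchings in [1, 8, 9].
- Opening one alternating cycle at an extremum of a Lagrangian cost is the "gasoline" argument of [5].
- Repeated halving goes back to [10, 13].
- Obtaining lower bounds on the parts from upper bounds and the total size comes from [1].
- Truncating both matroids is used in [2].

## 2. Splitting alternating loops

We use the case $r=2$ of [4, Theorem 2.2], a form of the Hobby–Rice theorem.

**Splitting theorem.** *For every continuous $\gamma:[0,L]\to\mathbb R^m$ there are points $0=t_0\le t_1\le\dots\le t_{m+1}=L$ and signs $s_j\in\{\pm1\}$ such that*
$$\sum_{j=1}^{m+1}s_j\big(\gamma(t_j)-\gamma(t_{j-1})\big)=0.$$

**Lemma 5.** *Let $X,X'$ be matchings in a graph with nonnegative edge weights $w_1,\dots,w_m$. There is a matching $Z$ with*
$$|Z|\ge\frac{|X|+|X'|}2-m\qquad\text{and}\qquad w_i(Z)\le\frac{w_i(X)+w_i(X')}2\quad\text{for all }i.$$

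*Proof.* The symmetric difference of $X$ and $X'$ consists of alternating paths and cycles. List its edges as $e_1,\dots,e_L$, one component at a time and in order along each component. Represent $e_t$ by the bead $[t-1,t]$, and spread its weights uniformly over the bead.

Let $\gamma$ be continuous and piecewise linear. On the bead of $e$, give it slope $(w_i(e))_i$ if $e\in X$, and slope $-(w_i(e))_i$ if $e\in X'$. The splitting theorem divides $[0,L]$ into signed pieces. Colour red the positive parts of the $X$-beads and the negative parts of the $X'$-beads, and colour the rest blue. The splitting equation says that red and blue have equal $w_i$-weight for every $i$.

Delete each $e_t$ for which $(t-1,t]$ contains one of $t_1,\dots,t_m$. From each cycle that has lost an edge, also delete its first listed edge. At most $2m$ edges are deleted.

Each surviving bead has a single colour. Two surviving edges with a common vertex lie in the same signed piece, so they have different colours. Thus the red survivors together with $X\cap X'$ form a matching, and so do the blue survivors together with $X\cap X'$. Both matchings satisfy the weight bounds, and their sizes sum to at least $|X|+|X'|-2m$. Take the larger one. ∎

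*Proof of Theorem 3.* Suppose first that $x$ is the average of a list of $2^k$ matchings, where $k\ge1$. Regard each half of the list as one matching in the disjoint union of $2^{k-1}$ copies of the graph. Apply Lemma 5 once to these two matchings. The result is a list of $2^{k-1}$ matchings whose average $x'$ satisfies
$$x'(E)\ge x(E)-m/2^{k-1}\qquad\text{and}\qquad w_i\cdot x'\le w_i\cdot x\quad\text{for all }i.$$
Repeat until one matching remains. The total loss is at most $m(2^{1-k}+\dots+\tfrac12+1)<2m$.

A general $x$ is the limit of a sequence of such averages. One matching works for infinitely many terms of the sequence, and hence for $x$. ∎

## 3. A contractibility lemma

In a directed multigraph, paths, cycles and connectivity are understood without regard to directions. Two parallel arcs form a cycle. For a vertex set $K$, let $\delta(K)$ be the set of arcs with exactly one end in $K$. A family of sets is *laminar* if any two members are nested or disjoint.

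Suppose each arc $e$ carries a variable $z_e$ in a compact interval $J_e$. A *monotone condition at $K$* is a closed subset of $\prod_{e\in\delta(K)}J_e$ that is preserved by both of the following operations, performed within the intervals:

- increasing the variable of an arc that leaves $K$;
- decreasing the variable of an arc that enters $K$.

An intersection of monotone conditions at $K$ is again a monotone condition at $K$.

**Lemma 6.** *Let $T$ be a directed forest. Let $\mathcal L$ be a laminar family of nonempty vertex sets, each inducing a subtree. Impose a monotone condition at each $K\in\mathcal L$. Then the set $Y\subseteq\prod_eJ_e$ of solutions is empty or contractible.*

*Proof.* Induct on $|V(T)|+|\mathcal L|$. We may assume that $Y\ne\emptyset$ and that $T$ has an arc.

Call a set a *block* if it is a maximal member of $\mathcal L$, or a single vertex lying in no member of $\mathcal L$. The blocks partition $V(T)$ into subtrees. Contracting them gives a forest, so some block $K$ has $|\delta(K)|\le1$.

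*Case 1: $K\in\mathcal L$.* If $\delta(K)=\emptyset$, the condition at $K$ is vacuous because $Y\neq\emptyset$. If $\delta(K)=\{e\}$, the condition restricts $z_e$ to a nonempty compact subinterval. Take that subinterval as the new $J_e$ and restrict the other conditions accordingly. In either case we can remove $K$ from $\mathcal L$ without changing $Y$, and induction applies.

*Case 2: $K=\{v\}$, where $v$ lies in no member of $\mathcal L$.* If $v$ is isolated, delete it and apply induction. Otherwise $v$ is a leaf with a single arc $e$. Every $K'\in\mathcal L$ with $e\in\delta(K')$ contains the other end of $e$. Hence $e$ enters all such sets or leaves all of them.

Accordingly, move $z_e$ linearly to the lower or upper endpoint of $J_e$. This preserves all conditions, so it is a deformation retraction of $Y$. With $z_e$ fixed, the retract is the solution set of a system of the same kind on $T-v$. Induction applies. ∎

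## 4. Splitting a network: proof of Theorem 2

This section proves the existence statement. Optimality is proved in Section 5.

Let $B(M)$ denote the base polytope of $M$, the convex hull of its bases. We use two standard facts.

**(F1)** (Edmonds [6].) We have $B(M)=\{x\in P(M):x(E)=\operatorname{rk}_M(E)\}$. The intersection $B(M_1)\cap B(M_2)$ is the convex hull of the common bases.

**(F2)** (See [7, §2].) Every nonempty face of $B(M)$ equals $B(N)$ for a matroid $N$ on $E$ whose bases are bases of $M$. The linear space parallel to the affine hull of $B(N)$ is
$$\{p\in\mathbb R^E:\ p(C)=0\text{ for every connected component }C\text{ of }N\}.$$

Recall also that a matroid is the direct sum of its components. Independence and spanning can therefore be checked one component at a time.

### 4.1 Reductions and general position

Let $r=\lfloor x(E)\rfloor$. If $r=0$, take $I=\emptyset$. Otherwise scale $x$ down so that $x(E)=r$, and truncate both matroids to rank $r$. It suffices to treat this new instance, in which
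$$x\in P:=B(M_1)\cap B(M_2).$$

Fix $\varepsilon>0$. We will find a common independent set $I$ with
$$|I|\ge r-m+1\qquad\text{and}\qquad w_i(I)\le w_i\cdot x+3\varepsilon\quad\text{for all }i.\tag{1}$$
There are finitely many sets $I$, so letting $\varepsilon\to0$ then proves the theorem.

Let $\Lambda=\{\lambda\in\mathbb R_{\ge0}^m:\sum_i\lambda_i=1\}$. For vectors $\eta,a\in\mathbb R^E_{>0}$ to be chosen, put
$$c^\lambda=\eta+\sum_i\lambda_iw_i .$$
The *test functions* are the finitely many affine functions
$$\ell_{p,q}(\lambda)=p\cdot c^\lambda+q\cdot a,\qquad p,q\in\{-1,0,1\}^E.$$
Choose $\eta,a$ so that $\eta(E)\le\varepsilon$, $\;|E|\,a(E)\le\varepsilon$, and the following holds.

**(G)** For each $\lambda\in\Lambda$, the pairs $(p,q)$ with $\ell_{p,q}(\lambda)=0$ span a space of dimension at most $m-1$.

To see that this is possible, fix $m$ linearly independent pairs $(p_j,q_j)$. The linear map $(\eta,a)\mapsto(p_j\cdot\eta+q_j\cdot a)_{j=1}^m$ is onto $\mathbb R^m$. The corresponding test functions have a common zero only if the image of $(\eta,a)$ lies in
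$$\Big\{\big(-p_j\cdot\textstyle\sum_i\lambda_iw_i\big)_{j=1}^m:\lambda\in\Lambda\Big\}.$$
This set lies in an affine subspace of dimension at most $m-1$. So (G) excludes only finitely many null sets of choices $(\eta,a)$.

Say that $\mu\in\Lambda$ *refines* $\lambda\in\Lambda$ if every test function that is nonzero at $\lambda$ has the same sign at $\mu$. In that case every test function $\ell$ satisfies
$$\ell(\lambda)>0\Rightarrow\ell(\mu)>0,\qquad\qquad \ell(\mu)\ge0\Rightarrow\ell(\lambda)\ge0.\tag{2}$$

### 4.2 The network and its openings

Fix $\lambda\in\Lambda$ and write $c=c^\lambda$. All objects in this subsection depend on $\lambda$.

Let $F$ be the face of $P$ on which $c$ is minimized. For $j=1,2$, let $B(N_j)$ be the smallest face of $B(M_j)$ containing $F$, and let $V_j$ be the set of components of $N_j$.

Define a directed bipartite multigraph $H$ with vertex set $V=V_1\sqcup V_2$ and arc set $E$. The arc $e$ goes from the component $e^-\in V_1$ containing $e$ to the component $e^+\in V_2$ containing $e$. A traversed path or cycle has a *signed vector* in $\{-1,0,1\}^E$, with entry $+1$ on forward arcs and $-1$ on backward arcs.

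Let $p$ be the signed vector of a cycle. At each of its vertices the cycle uses one forward arc and one backward arc. By (F2), $p$ is parallel to both $B(N_1)$ and $B(N_2)$. A relative interior point $y$ of $F$ lies in the relative interior of both these faces, by their minimality. Thus $y\pm tp\in P$ for small $t>0$. Since $y$ minimizes $c$, we get $c\cdot p=0$.

Consequently we can fix a potential $\varphi:V\to\mathbb R$ with
$$\varphi(e^+)-\varphi(e^-)=c_e>0\qquad\text{for all }e\in E.$$
Define the *height* of an arc by
$$h(e)=\varphi(e^-)+a_e .$$

- An arc is an *opening* if it has minimum height, with ties allowed, on some cycle containing it. Let $A$ be the set of openings.
- A nonempty set $K\subseteq V$ is a *summit* if $H[K]$ is connected and $h(f)<\varphi(v)$ for all $f\in\delta(K)$ and $v\in K$.

Choose a spanning tree of maximum total height in each component of $H$, and let $T$ be their union. We also write $T$ for its arc set.

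**Lemma 7.**

1. $E\setminus T\subseteq A$.
2. $|A|\le m-1$.
3. *The summits form a laminar family. Each summit $K$ induces a subtree of $T$, and every arc of $\delta(K)$ enters $K$.*

*Proof.* (1) By the maximality of $T$, each $f\notin T$ has minimum height on its fundamental cycle.

(2) We assign to each opening a pair $(p,q)$ whose test function vanishes at $\lambda$.

To $f\notin T$ assign $(p_f,0)$, where $p_f$ is a signed vector of its fundamental cycle.

Now let $e\in A\cap T$, and take a cycle on which $e$ has minimum height. This cycle contains another arc $f$ joining the two trees created by deleting $e$ from $T$. Then $f\notin T$ and $h(f)\ge h(e)$. Also $e$ lies on the fundamental cycle of $f$, so $h(f)\le h(e)$. Let $p$ be the signed vector of the path in $T$ from $f^-$ to $e^-$. Then
$$p\cdot c+a_e-a_f=h(e)-h(f)=0.$$
Assign to $e$ the pair $(p,\mathbf 1_e-\mathbf 1_f)$.

These $|A|$ pairs are linearly independent. Indeed, for $e\in A\cap T$, only the pair assigned to $e$ has $q_e\ne0$. For $f\notin T$, only the pair assigned to $f$ has a nonzero $f$-coordinate in its first vector. Now (G) gives $|A|\le m-1$.

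(3) Let $K$ be a summit and put $s=\min_K\varphi$. Every arc with its tail in $K$ has height greater than $s$, while every arc of $\delta(K)$ has height less than $s$. So no arc leaves $K$, and $K$ is the vertex set of a component of $(V,\{e:h(e)\ge s\})$. As $s$ varies, such components form a laminar family.

By the proof of (1), the ends of an arc of height at least $s$ are joined in $T$ by arcs of height at least $s$. Hence $T[K]$ is connected. ∎

### 4.3 The space of reassemblies

By (F1), $F$ contains a common base $B$. It is a base of both $N_1$ and $N_2$. For a summit $K$, put $b(K)=|B\cap\delta(K)|$. Since no arc leaves $K$,
$$b(K)=\sum_{v\in K\cap V_2}\operatorname{rk}_{N_2}(v)-\sum_{u\in K\cap V_1}\operatorname{rk}_{N_1}(u).$$
Thus $b(K)$ does not depend on the choice of the common base $B\in F$.

Let $Y_\lambda$ be the set of all $z\in[0,1]^E$ satisfying the following conditions.

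- **(Y1)** $\{e:z_e=1\}\cup A$ spans $N_1$.
- **(Y2)** $\{e:z_e>0\}$ is independent in $N_2$.
- **(Y3)** $z(\delta(K))\le b(K)$ for every summit $K$.

**Proposition 8.**

(a) *$Y_\lambda$ is nonempty and contractible.*

(b) *For each $z\in Y_\lambda$, the set $\{e:z_e=1\}$ contains a common independent set of $M_1,M_2$ of size at least $r-m+1$.*

(c) *Each $z\in Y_\lambda$ satisfies $c^\lambda\cdot z\le c^\lambda\cdot x+\varepsilon$.*

(d) *If $\mu$ refines $\lambda$, then $Y_\mu\subseteq Y_\lambda$.*

*Proof of (a).* We have $B\in Y_\lambda$. Since $E\setminus T\subseteq A$, decreasing all coordinates outside $T$ linearly to zero preserves (Y1)–(Y3). So $Y_\lambda$ deformation retracts onto its subset of vectors supported on $T$.

On these vectors, (Y1) consists of one condition at each $u\in V_1$. That condition involves only arcs leaving $u$ and is preserved by increasing their variables. Likewise, (Y2) consists of one condition at each $v\in V_2$. It involves only arcs entering $v$ and is preserved by decreasing their variables. All these conditions define unions of faces of cubes, so they are closed.

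By Lemma 7(3), condition (Y3) at a summit $K$ is a monotone condition at $K$. By the same lemma, the summits and the singletons together form a laminar family of subtrees of $T$. Lemma 6 applies.

*Proof of (b).* Let $S=\{e:z_e=1\}$. By (Y1) and Lemma 7(2),
$$\operatorname{rk}_{N_1}(S)\ge r-|A|\ge r-m+1.$$
A maximal $N_1$-independent subset of $S$ is also $N_2$-independent, by (Y2). Finally, independence in $N_j$ implies independence in $M_j$.

*Proof of (c).* For $s\in\mathbb R$, put
$$U_s=\{v:\varphi(v)>s\},\qquad D_s=\{e:\varphi(e^-)\le s<\varphi(e^+)\}.$$
Because $c>0$, we have $D_s=\delta(U_s)$ and
$$c\cdot z=\int_{\mathbb R}z(D_s)\,ds .$$

Suppose that $s$ lies in none of the intervals $[\varphi(e^-),h(e)]$. Then every $f\in D_s$ has $h(f)<s$, so every component $K$ of $H[U_s]$ is a summit. The corresponding sets $\delta(K)$ are disjoint and have union $D_s$. Summing (Y3) gives $z(D_s)\le|B\cap D_s|$.

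The remaining values of $s$ have measure at most $a(E)$, and for them $z(D_s)\le|E|$. Since $B$ minimizes $c$ over $P$,
$$c\cdot z\le c\cdot B+|E|\,a(E)\le c\cdot x+\varepsilon .$$

*Proof of (d).* Use primes for the objects belonging to $\mu$.

The difference between the costs of two common bases is a test function. By (2), a common base that is optimal for $c^\mu$ is optimal for $c^\lambda$. Hence $F'\subseteq F$ and $B(N_j')\subseteq B(N_j)$. In particular, independent sets of $N_j'$ are independent in $N_j$, and spanning sets of $N_j'$ span $N_j$.

If $e,f$ lie in one component of $N_j'$, then $\mathbf 1_e-\mathbf 1_f$ is parallel to $B(N_j')$ and hence to $B(N_j)$. By (F2), they lie in one component of $N_j$. Thus $H$ is obtained from $H'$ by identifying vertices. Let $\pi:V'\to V$ be the identification map.

If $p$ is the signed vector of a path from $u$ to $v$ in $H'$, then
$$\varphi'(v)-\varphi'(u)=p\cdot c^\mu,\qquad \varphi(\pi v)-\varphi(\pi u)=p\cdot c^\lambda .$$
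Let arcs $e,f$ and a vertex $v$ lie in one component of $H'$. Then $h'(f)-h'(e)$ and $h(f)-h(e)$ are the values of one test function at $\mu$ and at $\lambda$. The same is true of $\varphi'(v)-h'(f)$ and $\varphi(\pi v)-h(f)$. By (2),
$$h'(e)\le h'(f)\ \Rightarrow\ h(e)\le h(f),\tag{3}$$
$$h(f)<\varphi(\pi v)\ \Rightarrow\ h'(f)<\varphi'(v).\tag{4}$$

Let $e\in A'$, and take a cycle of $H'$ on which $e$ minimizes $h'$. By (3), $e$ also minimizes $h$ among the arcs of this cycle. In $H$ these arcs form a closed trail, which contains a cycle through $e$. Hence $A'\subseteq A$. It follows that every $z\in Y_\mu$ satisfies (Y1) and (Y2) for $\lambda$.

For (Y3), let $K$ be a summit of $H$, and let $K_1,\dots,K_t$ be the vertex sets of the components of $H'[\pi^{-1}(K)]$. Then $\delta(K)$ is the disjoint union of the sets $\delta'(K_j)$. By (4), each $K_j$ is a summit of $H'$. Choose a common base $B\in F'\subseteq F$. For $z\in Y_\mu$ we obtain
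$$z(\delta(K))=\sum_jz(\delta'(K_j))\le\sum_j|B\cap\delta'(K_j)|=|B\cap\delta(K)|=b(K).$$
This proves (d). ∎

### 4.4 The fixed point

The zero sets of the test functions subdivide $\Lambda$ into polytopes. Choose a triangulation refining this subdivision. Each test function then has constant sign on the relative interior of each simplex. Take the triangulation so fine that
$$|(c^\lambda-c^\mu)\cdot(z-x)|\le\varepsilon\tag{5}$$
whenever $\lambda,\mu$ lie in a common simplex and $z\in[0,1]^E$.

Let $\lambda_\sigma$ be the barycentre of a simplex $\sigma$. If $\sigma$ is a face of $\tau$, then $\lambda_\tau$ refines $\lambda_\sigma$, by continuity of the test functions.

A simplex $\rho$ of the barycentric subdivision corresponds to a chain $\sigma_0\subset\dots\subset\sigma_k$. Put $Y(\rho)=Y_{\lambda_{\sigma_0}}$. By Proposition 8(d), we have $Y(\rho')\subseteq Y(\rho)$ whenever $\rho'$ is a face of $\rho$.

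We construct a continuous map $g:\Lambda\to[0,1]^E$ with $g(\rho)\subseteq Y(\rho)$ for every $\rho$, by induction over skeleta. At a vertex $\rho$, choose any point of $Y(\rho)$. For a higher-dimensional simplex $\rho$, the map already defined on its boundary takes values in $Y(\rho)$. That space is contractible by Proposition 8(a), so the map extends over $\rho$.

Let $\lambda\in\rho$, and put $\mu=\lambda_{\sigma_0}$. Both points lie in $\sigma_k$, and $g(\lambda)\in Y_\mu$. Proposition 8(c) and (5) give $c^\lambda\cdot(g(\lambda)-x)\le2\varepsilon$. Define
$$d_i(\lambda)=w_i\cdot(g(\lambda)-x)-3\varepsilon .$$
Since $\eta\cdot g(\lambda)\ge0$ and $\eta\cdot x\le\varepsilon$, we conclude that
$$\sum_i\lambda_id_i(\lambda)\le0\qquad\text{for all }\lambda\in\Lambda.\tag{6}$$

Write $d_i^+=\max(d_i,0)$ and $D=\sum_id_i^+$. By Brouwer's theorem, the map
$$\lambda\longmapsto\left(\frac{\lambda_i+d_i^+(\lambda)}{1+D(\lambda)}\right)_{i=1}^m$$
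has a fixed point $\lambda^*\in\Lambda$. At this point $D\lambda_i^*=d_i^+$ for all $i$. If $D>0$ there, then
$$\sum_i\lambda_i^*d_i=\frac1D\sum_i(d_i^+)^2>0,$$
contradicting (6). Hence $w_i\cdot g(\lambda^*)\le w_i\cdot x+3\varepsilon$ for every $i$.

By Proposition 8(b), the coordinates equal to $1$ in $g(\lambda^*)$ contain a common independent set $I$ of size at least $r-m+1$. The weights are nonnegative, so $w_i(I)\le w_i\cdot g(\lambda^*)$. This proves (1), and with it the existence statement of Theorem 2. ∎

## 5. Consequences and sharpness

### Proof of Theorem 1

Put $b_i=\lfloor x(E_i)\rfloor$. Parts with $b_i\le1$ impose no requirement, so delete them from the ground set. If no part remains, take $I=\emptyset$. Otherwise let $m$ now denote the number of remaining parts.

Scale $x$ down on each part so that $x(E_i)=b_i-1/m$. The new vector still lies in both independence polytopes, and $x(E)=\sum_ib_i-1$ is an integer.

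Apply Theorem 2 with $w_i=\mathbf 1_{E_i}$. Since $|I\cap E_i|$ is an integer smaller than $b_i$, we obtain
$$|I\cap E_i|\le b_i-1\quad\text{for all }i,$$
while
$$|I|\ge\sum_ib_i-1-(m-1)=\sum_i(b_i-1).$$
Therefore $|I\cap E_i|=b_i-1$ for every remaining part. ∎

### Optimality in Theorem 2

For $m=1$ there is no loss to improve. Let $\Delta\ge m\ge2$.

Take $\Delta$ copies of $K_{\Delta,\Delta}$. From the $j$th copy delete one edge $u_jv_j$, with $u_j$ on the left side. Add the *links* $v_ju_{j+1}$, with indices modulo $\Delta$. Call the result a *ring*. It is a simple $\Delta$-regular bipartite graph on $2\Delta^2$ vertices.

The two sides of each copy have equal size. So a perfect matching of the ring uses the link at $u_j$ if and only if it uses the link at $v_j$. It therefore uses all the links or none.

Let $G$ be the disjoint union of $m-1$ rings, and let $x\equiv1/\Delta$. For $i<m$, let $E_i$ consist of the edges of the $i$th ring that are not links. Let $E_m$ consist of all links. Then
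$$x(E_i)=\Delta^2-1\quad(i<m),\qquad x(E_m)=m-1<\Delta .$$

Suppose a matching $Z$ satisfies $|Z\cap E_i|\le x(E_i)$ for all $i$. It cannot be perfect on the $i$th ring: using no links there violates the bound for $E_i$, and using all of them violates the bound for $E_m$. Hence $|Z|\le x(E)-(m-1)$. ∎

**Under-representation.** It was also conjectured in [1, §1.6] that there is a number $c(m)$ with the following property. For any $m$ edge sets $E_i$ in a bipartite graph, not necessarily disjoint, some matching $Z$ satisfies
$$|Z|\ge|E|/\Delta-c(m)\qquad\text{and}\qquad|Z\cap E_i|\le\lceil|E_i|/\Delta\rceil\quad\text{for all }i.$$
The value $c(m)=m/2$ was suggested there. Theorem 2 with $x\equiv1/\Delta$ shows that $c(m)=m$ works. The example above shows that $c(m)\ge m-1$ is necessary, so $m/2$ fails for every $m\ge3$.

### Proof of Corollary 4

By symmetry, $x\equiv n/|E|$ is the average of all perfect matchings of $G$. Use $m=2k+1$ nonnegative weights: the positive and negative parts of the $k$ coordinates of $\psi$, and the weight $1-\|\psi(e)\|_1$. On each edge these weights sum to $1$.

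We obtain a matching $Z_0$ with $w_i(Z_0)\le w_i\cdot x$ for all $i$. Its deficiency $d=n-|Z_0|$ is at most $2k$ for $K_{n,n}$, by Theorem 2, and at most $4k+2$ for $K_{2n}$, by Theorem 3.

The nonnegative numbers $w_i\cdot x-w_i(Z_0)$ sum to $d$. Hence
$$\Big\|\psi(Z_0)-\frac n{|E|}\psi(E)\Big\|_1\le d .$$
Completing $Z_0$ to a perfect matching adds $d$ edges and increases the error by at most $d$. ∎

The linear order is optimal for $K_{n,n}$. For even $n$, use each of the $k=2n$ standard basis vectors as the label of $n/2$ edges. Every perfect matching then has error at least $1/2$ in each coordinate.
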